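\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}\z@{.5\baselineskip}{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Deep}{\textsc{Deep}}

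\title[Every Floating Body at Once]{Every Floating Body at Once:\\ On Privately Estimating All Quantiles in High Dimensions\\ Without Distributional Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Known private estimators of high-dimensional quantiles assume that the data is regular, or return only one deep point, or pay polynomially in the number of bits used to record the data. We remove all three restrictions. For every finite domain $\cX\subset\RR^d$ we give an $(\eps,\delta)$-differentially private algorithm which, from
\[
n=\tilde O\left(\frac{d^{3/2}}{\eps\alpha^2}+\frac{d^{11}\log^*|\cX|}{\eps\alpha}\right)
\]
arbitrary records, outputs a synthetic distribution that gives every halfspace its correct mass up to $\alpha$. This one output estimates all directional quantiles, the Tukey depth of every point, and all floating bodies. Both terms are needed, up to logarithmic factors and the power of $d$ in the second. Earlier bounds for this task are polynomial in $\log|\cX|$.

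The proof reduces the problem to the one-dimensional interior point problem. Its central object is a \emph{scaffold}: a finite set of points such that, in every halfspace, the convex hull of the scaffold points captures almost all of the data. We build one privately by combining a robust form of Tyler's scatter matrix with random cuttings, which let polynomially many private computations do the work of exponentially many.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How many records does it take to describe the shape of a high-dimensional dataset under privacy constraints? We study this question for quantiles. Let $\mu$ be a distribution on $\RR^d$ and let $\theta$ be a unit vector. Write $Q_q(\mu,\theta)=\inf\{t:\mu(\langle x,\theta\rangle\le t)\ge q\}$ for the $q$-quantile in direction $\theta$. The \emph{floating body}
\[
F_q(\mu)=\bigcap_{\theta\in\mathbb S^{d-1}}\{x\in\RR^d:\langle x,\theta\rangle\le Q_q(\mu,\theta)\}
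\]
plays the role of an interquantile range. The \emph{Tukey depth} of a point is the infimum of the masses of the closed halfspaces containing it. All of these objects are read off from the function $H\mapsto\mu(H)$ on halfspaces, and our goal is to release that function in its entirety.

\begin{definition}
A randomized algorithm $\mathcal A$ is \emph{$(\eps,\delta)$-differentially private}, or $(\eps,\delta)$-DP, if $\PP(\mathcal A(X)\in E)\le e^\eps\,\PP(\mathcal A(X')\in E)+\delta$ for every event $E$ and all datasets $X,X'$ of $n$ records that differ in one record.
\end{definition}

Ben-Eliezer, Mikulincer and Zadik \cite{BMZ22} proposed the floating body as a target for private estimation and asked how little one must assume. For distributions with a density lower bound near the quantile and a well-rounded floating body, they estimate finitely many quantiles and the Steiner point, and they sample from the body.

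If nothing is assumed about the distribution, the precision of the data has to enter. On the line, the quantiles of $n$ points of $[N]=\{1,\dots,N\}$ can be released only if $n=\Omega(\log^*N)$ \cite{BNSV15}, where $\log^*$ is the iterated logarithm. A sequence of works beginning with \cite{BNS13} showed that this very small price is essentially the only one \cite{CLNSS23}. On the grid $[N]^d$, a sample of size $\mathrm{poly}(d)\log^*N$ is now known to suffice for finding \emph{one} deep point or learning \emph{one} halfspace \cite{NTY25,KT26}. For releasing \emph{all} halfspaces, a problem that goes back to Blum, Ligett and Roth \cite{BLR08}, the best bound we know of comes from private multiplicative weights \cite{HR10,GRU12} and equals\footnote{The notation $\tilde O$ hides powers of the logarithms of the displayed quantities, of $1/\delta$, and of the inverse failure probability. In our bounds it hides no dependence on the domain beyond powers of $\log\log^*|\cX|$.}
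\begin{equation}\label{eq:old}
n=\tilde O\left(\frac{d^{5/2}(\log N)^{3/2}}{\eps\alpha^2}\right).
\end{equation}
We show that the one-dimensional dependence on $N$ persists in every dimension, at a polynomial cost in $d$.

\subsection{Our Contributions}
Fix a public finite set $\cX\subset\RR^d$, such as a grid or the set of floating-point vectors. The input is an arbitrary sequence of $n$ points of $\cX$, and $\mu$ denotes its empirical distribution.

\paragraph{All quantiles at once.}
\begin{theorem}[informal]\label{thm:intro1}
There is an $(\eps,\delta)$-DP algorithm which, given
\[
n=\tilde O\left(\frac{d^{3/2}}{\eps\alpha^2}+\frac{d^{11}\log^*|\cX|}{\eps\alpha}\right)
\]
records, outputs a distribution $\hat\mu$ on $\cX$ such that, with probability at least $0.9$,
\[
|\hat\mu(H)-\mu(H)|\le\alpha\quad\text{for every halfspace }H.
\]
In particular, $F_{q-\alpha}(\mu)\subseteq F_q(\hat\mu)\subseteq F_{q+\alpha}(\mu)$ for all $q\in(\alpha,1-\alpha)$.
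\end{theorem}

We are not aware of an earlier bound that is polynomial in $d$ and sublogarithmic in $|\cX|$. Known lower bounds show that the first term cannot be improved, and that the second can be improved only in its power of $d$. Thus, for inverse-polynomial accuracy $\alpha\le d^{-10}/\log^*N$, the sample complexity on $[N]^d$ is $\tilde\Theta(d^{3/2}/(\eps\alpha^2))$; see Section~\ref{sec:apps}. In that range Theorem~\ref{thm:intro1} improves \eqref{eq:old} by a factor of $d$ even on the Boolean cube.

\paragraph{A private substitute for public data.}
An \emph{$\alpha$-cover} for $\mu$ is a family of halfspaces that contains, for every halfspace $H$, some $H'$ with $\mu(H\triangle H')\le\alpha$. A small cover makes private learning and query release easy, and the usual way to get one is to use public samples from $\mu$ \cite{ABM19,BCMNUW20}. Our main technical result builds a cover from the private data alone.

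\begin{theorem}[informal]\label{thm:intro2}
There is an $(\eps,\delta)$-DP algorithm which, given $n=\tilde O\big(\frac{d^{6}}{\eps\alpha^{3/2}}+\frac{d^{11}\log^*|\cX|}{\eps\alpha}\big)$ records, outputs with probability at least $0.9$ an $\alpha$-cover of size $\exp(\tilde O(d^2))$.
\end{theorem}

\paragraph{Polytopes and continuous data.}
The same cover handles intersections, unions and other Boolean combinations of $k$ halfspaces, at a cost polynomial in $k$. By rounding, it also handles distributions on $\RR^d$.

\begin{theorem}[informal]\label{thm:intro3}
Consider any distribution with all but $\alpha$ of its mass in a known ball of radius $R$. All of its directional quantiles can be privately estimated, up to $O(\alpha)$ in level and $\eta$ in position, from $\tilde O\big(\frac{d^{3/2}}{\eps\alpha^2}+\frac{d^{11}\log^*(2R/\eta)}{\eps\alpha}\big)$ samples.
\end{theorem}

\subsection{Further Comparison with \texorpdfstring{\cite{BMZ22,NTY25,BCMNUW20}}{Earlier Work}}

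The estimators of \cite{BMZ22} satisfy pure privacy ($\delta=0$), so their results and ours are formally incomparable. Passing to $\delta>0$ is unavoidable here, since pure privacy requires $\Omega(\log N)$ records already for $d=1$ (see \cite{BNS13}). In return, we need no density, no inradius and no fixed level $q$, and there is no charge per direction or per statistic.

The worst-case literature concentrates on a single output: a center point \cite{BMNS19,KSS20,NTY25,AAS26} or a classifier \cite{BMNS19,NTY25,KT26}. The best bounds in these works that are linear in $\log^*N$ are $\tilde O(d^{5.5}\log^*N)$ for center points \cite{NTY25} and $\tilde O(d^{2.5}\log^*N)$ for realizable learning \cite{KT26}. Theorem~\ref{thm:intro1} solves both tasks by post-processing, with a larger power of $d$. The converse is not automatic. The general reduction from release to learning \cite{BLM20} plays an online game whose length is governed by a Littlestone dimension, and for halfspaces this is of order at least $\log N$. Gao and Sheffet \cite{GS21} approximate Tukey regions in low dimension. Muthukrishnan and Nikolov \cite{MN12} answer halfspace queries with error that grows polynomially with the size of a public point set.

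Bassily et al.\ \cite{BCMNUW20} release all halfspaces from about $d/\alpha$ public and $d^2/(\eps\alpha^2)$ private samples. Our last step follows their plan of running multiplicative weights on a cover. We need no public samples, and an additional compression step lowers the leading term to $d^{3/2}/(\eps\alpha^2)$.

\subsection{General Approach}
Suppose that we have a finite list of classes of halfspaces, and for each class a region where membership of a point is still undetermined. We shrink all of these regions simultaneously, using two ideas.

\begin{itemize}
\item[1.] \emph{One region.} There is a choice of coordinates in which every hyperplane is far from an $\Omega(1/d)$ fraction of the data in the region. A coarse grid in these coordinates settles those points. The coordinates come from Tyler's scatter matrix \cite{Tyl87}, or equivalently Forster's transform \cite{For02}, which was used in this way for point location in \cite{HKLM20}. We express their quality by a quasi-concave depth on matrices, related to the shape depth of \cite{PV19}. We then optimize this depth privately by the coordinate-wise method of \cite{BMNS19,NTY25}.

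\item[2.] \emph{All regions.} There are $\exp(\tilde O(d^2))$ regions, far too many to treat separately. We treat a small random sample of them and intersect the hyperplanes of the resulting grids. By the theory of random cuttings \cite{Cla87,HW87}, the simplices obtained in this way are rarely cut by the grid of \emph{another} random region. That region therefore shrinks, although its grid is never computed and no privacy is spent on it. Reweighting, as in \cite{CW89,Mat92}, takes us from most regions to all of them.
\end{itemize}
The second step is close in spirit to inference arguments in active learning \cite{KLMZ17}. Here the saving is in privacy rather than in labels.

\subsection{Future Directions}
We have no reason to believe that the exponent $11$ is optimal, and the right power of $d$ at constant accuracy remains open. Our results concern sample complexity only, and we do not bound the running time. Synthetic data cannot be produced in time polynomial in $d$ under standard cryptographic assumptions, even for two-way marginals \cite{UV11}. It would be interesting to identify families of distributions for which efficient algorithms exist.

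\section{Why Scaffolds?}\label{sec:scaffold}

Throughout, a \emph{halfspace} is a set $\{h\ge0\}$ with $h:\RR^d\to\RR$ affine, possibly constant. Suppose we know which points of a finite set $V\subset\RR^d$ lie in a halfspace $H$. By convexity, this determines membership in $H$ for every point of $\cX$ outside the \emph{undetermined region}
\[
U_V(H)=\cX\setminus\big(\conv(V\cap H)\cup\conv(V\setminus H)\big).
\]

\begin{definition}
A finite set $V\subset\RR^d$ is an \emph{$\alpha$-scaffold} for $\mu$ if $\mu(U_V(H))\le\alpha$ for every halfspace $H$.
\end{definition}

On the line, a scaffold is a list of quantiles with mass at most $\alpha$ in each open gap. In general it is a relative of the halfspace containers of \cite{BKMS21}. Three properties make it convenient.

\paragraph{Monotonicity.} If $V\subseteq V'$ then $U_{V'}(H)\subseteq U_V(H)$. A failed or useless private computation never undoes earlier progress.

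\paragraph{A scaffold gives a cover.} The region $U_V(H)$ depends only on the \emph{trace} $V\cap H$. Two halfspaces with the same trace agree on $\cX\setminus U_V(H)$. Choosing one halfspace for each trace on an $\alpha$-scaffold therefore gives an $\alpha$-cover. By Sauer's lemma its size is at most $(|V|+1)^{d+1}$.

\paragraph{No scale and no genericity.} The definition is affinely invariant. It allows atoms, heavy lower-dimensional flats, and clusters at any number of scales. This is why the precision of the data will enter only through a one-dimensional subroutine.

\section{Preliminaries}

We take $\alpha,\beta,\delta\in(0,\frac12)$, $\eps\in(0,1]$ and $|\cX|\ge2$, and we set $\Lambda=\lceil\log_2(n/(\beta\delta))\rceil$. We write $A\lesssim B$ for $A\le C\Lambda^CB$ with an absolute constant $C$. A hypothesis $n\gtrsim B$ means that $n\ge C\Lambda^CB$ for a sufficiently large absolute constant $C$. It holds for all $n$ above some $\tilde O(B)$. Under the hypotheses of our theorems, $\Lambda$ exceeds any required constant, and $d$, $1/\alpha$, $1/\eps$ and $\log^*|\cX|$ are at most $2^\Lambda$.

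\subsection{Privacy Tools}
We use the following standard facts \cite{DR14}.
\begin{itemize}
\item \emph{Composition.} An adaptive composition of $s$ algorithms, each $\big(\eps/(3\sqrt{s\ln(2/\delta)}),\ \delta/(2s)\big)$-DP, is $(\eps,\delta)$-DP.
\item \emph{The exponential mechanism.} Let $\cK$ be a public finite set, and suppose each score $s(\kappa)$ changes by at most $1/n$ when one record changes. Drawing $\kappa\in\cK$ with probability proportional to $2^{\lambda s(\kappa)}$ is $(2\lambda/n,0)$-DP. With probability at least $1-\zeta$, the score of the result is within $\lambda^{-1}\log_2(|\cK|/\zeta)$ of the maximum.
\end{itemize}

\begin{proposition}[Interior point; \cite{CLNSS23}, as stated in {\cite[Theorem 8]{NTY25}}]\label{prop:ip}
Let $T\subset\RR$ be finite. There is an $(\eps_0,\delta_0)$-DP algorithm $T^t\to T$ whose output lies between its smallest and largest inputs with probability at least $1-\zeta$, provided that $t\ge C\eps_0^{-1}\log^*|T|\cdot\log^2\big(\log^*|T|/(\zeta\delta_0)\big)$.
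\end{proposition}

\begin{proposition}[Private multiplicative weights; \cite{HR10,GRU12}]\label{prop:pmw}
Let $\mathcal Q$ be a family of subsets of a finite domain $\Pi$. There is an $(\eps,\delta)$-DP algorithm which, with probability at least $1-\beta$, estimates the empirical mass of every member of $\mathcal Q$ within $\alpha$, provided that $n\gtrsim\sqrt{\log(2|\Pi|)}\,\log(2|\mathcal Q|)/(\eps\alpha^2)$.
\end{proposition}

\subsection{Geometric Tools}
Recall that $s$ affine functions on $\RR^d$ take at most $(2s+1)^d$ sign patterns in $\{-,0,+\}^s$.

\begin{proposition}[Nets; \cite{HW87,BEHW89}]\label{prop:net}
Let $\mathcal R$ be a family of subsets of a finite probability space. Suppose that $\mathcal R$ has at most $(As)^v$ traces on any $s\ge1$ points, where $A\ge2$ and $v\ge1$. Let $\rho,\zeta\in(0,\frac12]$. With probability at least $1-\zeta$, an i.i.d.\ sample of size at least $C\rho^{-1}(v\log(Av/\rho)+\log(1/\zeta))$ meets every member of $\mathcal R$ of measure greater than $\rho$.
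\end{proposition}

\begin{proposition}[Tyler's scatter matrix; \cite{Tyl87,KT88}]\label{prop:tyler}
Let $W$ be a real vector space of dimension $r$, and let $y$ be a finitely supported random vector in $W\setminus\{0\}$. Suppose that $\PP(y\in W')<\dim(W')/r$ for every subspace $0\ne W'\subsetneq W$. Then there is a Euclidean structure on $W$ in which $z=y/\|y\|$ satisfies $\EE[zz^\top]=I/r$.
\end{proposition}

\section{A Private Algorithm for Scaffolds}

The following theorem drives all of our results. By Section~\ref{sec:scaffold}, it contains Theorem~\ref{thm:intro2}.

\begin{theorem}\label{thm:main}
Let $\cX\subset\RR^d$ be finite, and suppose that
\begin{equation}\label{eq:main}
n\gtrsim\frac{d^6}{\eps\alpha^{3/2}}+\frac{d^{11}\log^*|\cX|}{\eps\alpha}.
\end{equation}
There is an $(\eps,\delta)$-DP algorithm on $\cX^n$ that always outputs a set $V\subset\RR^d$ with $|V|\le2^{O(d\Lambda)}$. For every input, $V$ is an $\alpha$-scaffold for $\mu$ with probability at least $1-\beta$.
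\end{theorem}

The algorithm touches the data only through the exponential mechanism and Proposition~\ref{prop:ip}. The size of $\cX$ enters only through the latter.

\section{Applications}\label{sec:apps}

\paragraph{Synthetic data.}
Fix $\varphi:\{0,1\}^k\to\{0,1\}$. Let $\mathcal R_\varphi$ be the family of sets
\[
\varphi(H_1,\dots,H_k)=\{x:\varphi(\mathbf 1_{H_1}(x),\dots,\mathbf 1_{H_k}(x))=1\},
\]
where $H_1,\dots,H_k$ are halfspaces. The identity function gives halfspaces, and conjunction gives polyhedra with at most $k$ facets. We prove the next theorem in Section~\ref{sec:release}.

\begin{theorem}\label{thm:release}
Let $\cX\subset\RR^d$ be finite, and suppose that
\[
n\gtrsim\frac{kd^{3/2}}{\eps\alpha^2}+\frac{k^2d^{11}\log^*|\cX|}{\eps\alpha}.
\]
There is an $(\eps,\delta)$-DP algorithm on $\cX^n$ that outputs a distribution $\hat\mu$ on $\cX$. For every input, with probability at least $1-\beta$, it satisfies $|\hat\mu(R)-\mu(R)|\le\alpha$ for all $R\in\mathcal R_\varphi$.
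\end{theorem}

Since $\cX$ is arbitrary, we may first map each point to its vector of monomials of degree at most $s$. The theorem therefore also covers polynomial inequalities of degree $s$, with $\binom{d+s}{s}$ in place of $d$.

\paragraph{Quantiles, depth and floating bodies.}
\begin{corollary}
For halfspaces, on the success event of Theorem~\ref{thm:release}, the Tukey depths of $\hat\mu$ and $\mu$ differ by at most $\alpha$ everywhere. Moreover, for all $\theta$ and all $q\in(\alpha,1-\alpha)$,
\[
Q_{q-\alpha}(\mu,\theta)\le Q_q(\hat\mu,\theta)\le Q_{q+\alpha}(\mu,\theta)
\quad\text{and}\quad
F_{q-\alpha}(\mu)\subseteq F_q(\hat\mu)\subseteq F_{q+\alpha}(\mu).
\]
\end{corollary}
\begin{proof}
Depth is an infimum of masses of halfspaces. In each direction the two distribution functions differ by at most $\alpha$, which gives the bounds on quantiles. Intersecting over $\theta$ gives the inclusions.
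\end{proof}

This proves Theorem~\ref{thm:intro1}. The next corollary is Theorem~\ref{thm:intro3}.

\begin{corollary}\label{cor:cont}
Let $R\ge\eta>0$ and $n\gtrsim\frac{d^{3/2}}{\eps\alpha^2}+\frac{d^{11}\log^*(2R/\eta)}{\eps\alpha}$. There is an $(\eps,\delta)$-DP algorithm on $(\RR^d)^n$ with the following property. If the records are i.i.d.\ from any distribution $\mathcal D$ with $\mathcal D(\|x\|_2>R)\le\alpha$, then with probability at least $1-2\beta$ its output $\hat\mu$ satisfies
\[
Q_{q-3\alpha}(\mathcal D,\theta)-\eta\le Q_q(\hat\mu,\theta)\le Q_{q+3\alpha}(\mathcal D,\theta)+\eta
\]
for all $\theta$ and all $q\in(3\alpha,1-3\alpha)$.
\end{corollary}
\begin{proof}
Let $\cX$ be an $\eta$-net of the ball of radius $R$, of size at most $(3R/\eta)^d$. Then $\log^*|\cX|\lesssim\log^*(2R/\eta)$. Round each record to a nearest point of $\cX$ and apply Theorem~\ref{thm:release}. By the Vapnik--Chervonenkis inequality, with probability $1-\beta$ the rounded sample is within $\alpha$ of the rounded distribution on all halfspaces. Rounding moves all but $\alpha$ of the mass by at most $\eta$. Hence the distribution functions $G$ of $\mathcal D$ and $\hat G$ of $\hat\mu$, in any direction, satisfy $G(t-\eta)-3\alpha\le\hat G(t)\le G(t+\eta)+3\alpha$ for all $t$. The claim follows.
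\end{proof}

Suppose in addition, as in \cite{BMZ22}, that every marginal has density at least $L$ within distance $r$ of its $q$-quantile, and that $3\alpha<Lr$. Then all $q$-quantiles are recovered within $\eta+3\alpha/L$. The Steiner point of $F_q(\hat\mu)$, projections onto it, and any number of uniform samples from it come at no further cost in privacy.

\paragraph{Optimality.}
Let $\cX=[N]^d$ with $N\ge2$, let $\beta$ be a small constant, and let $\delta$ be a sufficiently small inverse polynomial in $n$. The domain contains a Boolean cube, on which every conjunction is a halfspace. Bun, Ullman and Vadhan \cite[Theorem 1.3 and Section 5.1]{BUV18} show that releasing all conjunctions requires $n=\tilde\Omega(d^{3/2}/(\eps\alpha^2))$. Their bound holds for sufficiently small $\alpha\ge d^{-c}$, for any fixed $c$. It matches Theorem~\ref{thm:intro1} whenever also $\alpha\le d^{-10}/\log^*N$.

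The domain also contains $N$ collinear points. So $n=\Omega(\log^*N/(\eps\alpha))$ by \cite{BNSV15} and the reductions in \cite[Lemmas 2.6 and 2.7]{BUV18}. For learning halfspaces, the stronger bound $\Omega(d\log^*N/(\eps\alpha))$ was recently proved in \cite{DS26}.

\section{Proof of Main Result: Theorem \ref{thm:main}}

Set $D=d+1$ and $\gamma=1/(8D)$, and write $\hat x=(x,1)\in\RR^D$. We identify affine functions on $\RR^d$ with vectors of $\RR^D$ through $h(x)=\langle h,\hat x\rangle$. An affine function \emph{cuts} a finite set $\sigma$ if it takes both a strictly positive and a strictly negative value on $\sigma$. A family of functions cuts $\sigma$ if one of its members does.

\paragraph{Organization.} Sections~\ref{sec:frames} and~\ref{sec:deep} deal with one region. Section~\ref{sec:alg} defines the algorithm and proves that it is private. Section~\ref{sec:batch} shows that sampled regions help unsampled ones, and Section~\ref{sec:together} concludes.

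\subsection{Proof Sketch}
The algorithm collects hyperplanes, and $V$ is the set of their intersection points. It runs in stages. Each stage lowers the bound on $\max_H\mu(U_V(H))$ by a factor $1-\gamma/4$.

At the start of a stage we freeze the list of traces on $V$, together with their undetermined regions. A stage then consists of batches. A batch samples regions, favoring those that have not yet shrunk, and adds a private grid, which we call a \emph{frame}, for each of them. At least half of all regions, by weight, shrink as a result. The number of batches is therefore logarithmic in the length of the list.

Finally, a point that lies in many regions needs only a few samples before its simplex is small enough. We group the points by the frequency with which they appear and sample at a different rate for each group. Every record then takes part in only $\tilde O(d^3)$ frames per batch, which yields the factor $1/\alpha$ in the second term of \eqref{eq:main}.

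\subsection{Deep Matrices and Their Frames}\label{sec:frames}
Let $\cM$ be the convex set of positive semidefinite $D\times D$ matrices of trace one. For $h\in\RR^D$ and $A\succeq0$, put
\[
R_{h,A}=\{x\in\cX:8D\,h(x)^2\ge\hat x^\top A\hat x\}.
\]
For a finite measure $\nu$ on $\cX$ and $M\in\cM$, define
\[
\dep_\nu(M)=\min\big\{\nu(R_{h,A}):h\in\RR^D,\ A\succeq0,\ h^\top Mh\ge\tr(AM)\big\}.
\]
This function takes finitely many values. It is also quasi-concave. Indeed, the constraint on $(h,A)$ is linear in $M$, so a pair that is feasible at some point of a segment is feasible at one of its endpoints.

\begin{lemma}\label{lem:exist}
For every nonzero $\nu$ there is $M\in\cM$ with $\dep_\nu(M)\ge\nu(\cX)/(4D)$.
\end{lemma}
\begin{proof}
Among the nonzero subspaces $W\subseteq\RR^D$ that maximize $\nu(\hat x\in W)/\dim W$, take one of least dimension $r$. Then $\nu(\hat x\in W)\ge r\nu(\cX)/D$. The law of $\hat x$, conditioned on lying in $W$, satisfies the hypothesis of Proposition~\ref{prop:tyler}. Let $b_1,\dots,b_r$ be an orthonormal basis for the resulting Euclidean structure, and let $z$ be $\hat x$ normalized in that structure. As a $D\times D$ matrix,
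\[
M_0:=\EE[zz^\top]=\frac1r\sum_{i\le r}b_ib_i^\top.
\]
Set $M=M_0/\tr M_0$. Let $(h,A)$ be feasible for $M$, and put $w=h^\top M_0h$. Then $\EE\langle h,z\rangle^2=w\ge\EE[z^\top Az]$.

If $w=0$, then $z^\top Az=0$ almost surely, so $x\in R_{h,A}$ almost surely. Suppose that $w>0$. By Cauchy--Schwarz, $\langle h,z\rangle^2\le\sum_i\langle h,b_i\rangle^2=rw$, and hence $\PP(\langle h,z\rangle^2\ge w/2)\ge1/(2r)$. By Markov's inequality, $\PP(z^\top Az>4Dw)\le1/(4r)$. So $8D\langle h,z\rangle^2\ge z^\top Az$ with probability at least $1/(4r)$. In both cases $\nu(R_{h,A})\ge\nu(\hat x\in W)/(4r)\ge\nu(\cX)/(4D)$.
\end{proof}

For each $M\in\cM$, of rank $r$ say, fix a basis $b_1,\dots,b_D$ of $\RR^D$ with $M=\sum_{i\le r}b_ib_i^\top$. Let $u_1,\dots,u_D$ be the dual basis, viewed as affine functions. With $K=3D^2$, the \emph{frame} of $M$ is
\[
g(M)=\Big\{u_i-\frac sKu_j:\ 1\le i,j\le D,\ s\in\mathbb Z,\ |s|\le K\Big\}.
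\]
It has at most $7D^4$ members.

\begin{lemma}\label{lem:frame}
For every $M\in\cM$ and every halfspace $H$ there is a set $Y\subseteq\cX$ with $\nu(Y)\ge\dep_\nu(M)$ and the following property. Suppose that $x\in Y$ is a convex combination, with strictly positive weights, of a finite set $\sigma\subset\RR^d$ that is not cut by $g(M)$. Then $\sigma\subseteq H$ or $\sigma\cap H=\emptyset$.
\end{lemma}
\begin{proof}
Let $H=\{h\ge0\}$. Write $h=\sum_ih_iu_i$ and $w=h^\top Mh=\sum_{i\le r}h_i^2$. For $c>0$ consider
\[
A=\frac wr\sum_{i\le r}u_iu_i^\top+c\sum_{i>r}u_iu_i^\top .
\]
We have $\tr(AM)=w$, so $Y=R_{h,A}$ has measure at least $\dep_\nu(M)$. Since $\cX$ is finite, we can take $c$ so large that $u_i(x)=0$ for all $x\in Y$ and all $i>r$.

Let $x$ and $\sigma$ be as in the statement, and let $v\in\sigma$. No $f\in g(M)$ cuts $\sigma$, and the weights are positive. Therefore
\begin{equation}\label{eq:signs}
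f(x)\ge0\Rightarrow f(v)\ge0\qquad\text{and}\qquad f(x)\le0\Rightarrow f(v)\le0\qquad\text{for all }f\in g(M).
\end{equation}
In particular, $u_i(v)=0$ for $i>r$. Choose $j\le r$ maximizing $|u_j(x)|$. This value is nonzero because $\hat x\ne0$. Replacing $b_j$ by $-b_j$ changes the members of the frame only by signs, so we may assume that $u_j(x)>0$.

For each $i$ there is an integer $s\in[-K,K)$ with $\frac sKu_j(x)\le u_i(x)\le\frac{s+1}Ku_j(x)$. By \eqref{eq:signs}, the same inequalities hold at $v$. They force $u_j(v)\ge0$, and $u_j(v)=0$ would force $\hat v=0$. Thus $u_j(v)>0$, and $u_i/u_j$ differs by at most $1/K$ between $x$ and $v$. It follows that
\[
\left|\frac{h(v)}{u_j(v)}-\frac{h(x)}{u_j(x)}\right|\le\frac1K\sum_{i\le r}|h_i|\le\frac{\sqrt{rw}}K.
\]
On the other hand, $x\in Y$ gives $|h(x)|/u_j(x)\ge\sqrt{w/(8Dr)}$. If $w>0$, then $h(v)$ and $h(x)$ have the same nonzero sign, because $K>r\sqrt{8D}$. If $w=0$, then $h(v)=h(x)=0$. In both cases $v\in H$ if and only if $x\in H$.
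\end{proof}

\subsection{Finding a Deep Matrix Privately}\label{sec:deep}
We adapt the procedure of \cite{NTY25}. View symmetric matrices as vectors with $p=D(D+1)/2$ coordinates. The procedure $\Deep(U)$ takes a public set $U\subseteq\cX$, and has parameters $t,\eps_0,\delta_0$.

\begin{enumerate}
\item Assign each record independently and uniformly to one of $t$ blocks. Let $\nu_j$ put mass $t/n$ on each record of block $j$ that lies in $U$. Set $\cM_0=\cM$.
\item For $i=1,\dots,p$, do the following. For each block $j$, choose a maximizer $M^j$ of $\dep_{\nu_j}$ on $\cM_{i-1}$, by a fixed rule that depends only on $\nu_j$ and $\cM_{i-1}$. Apply Proposition~\ref{prop:ip} to the $i$th coordinates of $M^1,\dots,M^t$, obtaining $y_i$. Let $\cM_i$ consist of the matrices in $\cM_{i-1}$ whose $i$th coordinate is $y_i$.
\item Output the unique element of $\cM_p$.
\end{enumerate}

The domain $T$ in the $i$th application is the set of all $i$th coordinates that the rule can produce on $\cM_{i-1}$, over all multisets of at most $n$ points of $\cX$. This set is public and does not otherwise depend on $U$. Since $y_i\in T$, the set $\cM_i$ is never empty. Moreover $|T|\le(n+1)^{|\cX|}$, so $\log^*|T|\lesssim\log^*|\cX|$. We will have $\log(1/\delta_0)=O(\Lambda)$, and so we can choose
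\begin{equation}\label{eq:t}
t\lesssim\log^*|\cX|/\eps_0
\end{equation}
such that each application fails with probability at most $1/(2np)$.

For a fixed assignment to blocks, changing one record changes at most one input of each application. So $\Deep(U)$ is then an adaptive composition of $p$ algorithms that are $(\eps_0,\delta_0)$-DP. It ignores all records outside $U$.

\begin{lemma}\label{lem:deep}
Let $\nu$ be the restriction of $\mu$ to $U$. If $\mu(U)\ge\alpha'$ and $n\gtrsim d^7t/\alpha'$, then with probability at least $1-1/n$ the output $M$ of $\Deep(U)$ satisfies $\dep_\nu(M)\ge\gamma\mu(U)$.
\end{lemma}
\begin{proof}
Put $\tau=\mu(U)/(4D)$ and $\Delta=\tau/(4p)$. For a fixed set $R$, the variable $(n/t)\nu_j(R)$ is binomial with mean $(n/t)\nu(R)$. Apply the two-sided Chernoff bound if $\nu(R)\le\tau$, and the lower-tail bound otherwise. This gives
\[
\PP\Big(\big|\min\{\tau,\nu_j(R)\}-\min\{\tau,\nu(R)\}\big|>\Delta\Big)\le2\exp\Big(-\frac{\tau n}{48p^2t}\Big).
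\]
The sets $R_{h,A}$ are defined by homogeneous linear inequalities in $\hat x\hat x^\top\in\RR^p$. They therefore have at most $(n+1)^p$ traces on the data. Take a union bound over traces and blocks. Since $Dp^3=O(d^7)$, with probability at least $1-1/(2n)$ the functions $f=\min\{\tau,\dep_\nu\}$ and $f_j=\min\{\tau,\dep_{\nu_j}\}$ differ by at most $\Delta$ on $\cM$, for all $j$.

Assume this, and assume that all $p$ interior point computations succeed. In step $i$ each $M^j$ maximizes $f_j$ on $\cM_{i-1}$, so $f(M^j)\ge\max_{\cM_{i-1}}f-2\Delta$. The set $\cM_i$ meets a segment joining two of the $M^j$. By quasi-concavity, $\max_{\cM_i}f\ge\max_{\cM_{i-1}}f-2\Delta$. Lemma~\ref{lem:exist} gives $\max_{\cM_0}f=\tau$. Hence the output satisfies $f(M)\ge\tau-2p\Delta=\gamma\mu(U)$.
\end{proof}

\subsection{The Algorithm: Construction and Privacy}\label{sec:alg}
For a finite set $G$ of affine functions, let $V(G)$ be the set of points that are the unique common zero of some $d$ members of $G$. Set
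\[
J=\lceil\log_2(1/\alpha)\rceil,\qquad\Gamma=d^2\Lambda^2,\qquad m=d^3\Lambda^3.
\]
The algorithm maintains a growing set $G$, and $V$ always denotes $V(G)$. Initially $G$ consists of the $2d$ functions defining the facets of a cube that contains $\cX$.

There is one \emph{stage} for each value $a=(1-\gamma/4)^i$, $i=0,1,\dots$, that exceeds $\alpha$. Let $V_0$ be the value of $V$ when the stage begins, and let $\cK$ be the set of traces of halfspaces on $V_0$. For $\kappa\in\cK$, let $U_\kappa$ be the common value of $U_{V_0}(H)$ over all $H$ with trace $\kappa$. Define
\[
s_V(\kappa)=\max\{\mu(U_V(H)):V_0\cap H=\kappa\}\qquad\text{and}\qquad\lambda=\frac{4\Gamma}{\gamma a}.
\]
The stage consists of $2\Gamma$ \emph{batches}. In a batch, let $P$ be the distribution on $\cK$ proportional to $2^{\lambda s_V(\kappa)}$, where $V$ has its value at the start of the batch. The batch runs as follows.

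\begin{enumerate}
\item Draw $2^Jm$ independent samples $\kappa$ from $P$. For $x\in\cX$, let $\hat\pi(x)$ be the fraction of them with $x\in U_\kappa$. The \emph{level} $\ell(x)$ is the largest $j\in\{0,\dots,J\}$ with $\hat\pi(x)\le2^{-j}$.
\item For each $j=0,\dots,J$, draw $2^jm$ further independent samples $\kappa$ from $P$. For each of them, add the set $U_{\kappa,j}=\{x\in U_\kappa:\ell(x)=j\}$ to a list.
\item Delete from all sets in the list every point of $\cX$ that appears in more than $4m$ of them.
\item Run $\Deep$, with fresh randomness, on each set in the list. Add the frames of all the outputs to $G$.
\end{enumerate}
After the last stage, the algorithm outputs $V$.

The total number of batches is $B=O(d\Gamma\log(1/\alpha))\lesssim d^3$. Each batch makes at most $6m/\alpha$ draws. On every run, therefore,
\begin{equation}\label{eq:sizes}
|G|\le2^{O(\Lambda)},\qquad|V|\le|G|^d\le2^{O(d\Lambda)},\qquad3|\cK|\le3(|V_0|+1)^D\le2^\Gamma.
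\end{equation}

\begin{lemma}\label{lem:priv}
Under \eqref{eq:main}, the parameters of $\Deep$ can be chosen so that the algorithm is $(\eps,\delta)$-DP and $t\lesssim d^4\log^*|\cX|/\eps$.
\end{lemma}
\begin{proof}
We regard all draws and all outputs of $\Deep$ as released. It suffices to make each batch $(\eps_1,\delta_1)$-DP, where
\[
\eps_1=\frac{\eps}{3\sqrt{B\ln(2/\delta)}}\qquad\text{and}\qquad\delta_1=\frac\delta{2B}.
\]
Note that $1/\eps_1\lesssim d^{3/2}/\eps$.

Each score $s_V(\kappa)$ is a maximum of masses of public sets, so it has sensitivity at most $1/n$. Each draw is thus $(2\lambda/n,0)$-DP, and $\lambda\lesssim d^3/\alpha$. By composition, the draws of a batch are together $(\eps_1/2,\delta_1/2)$-DP as soon as $n\gtrsim\lambda\sqrt{m/\alpha}/\eps_1$. This follows from $n\gtrsim d^6/(\eps\alpha^{3/2})$.

Given the draws, the sets used in Step 4 are public, and every point of $\cX$ lies in at most $4m$ of them. Suppose that one record changes from $x$ to $x'$. The calls to $\Deep$ are independent, and a call whose set contains neither $x$ nor $x'$ has the same law on both inputs. Conditionally on the block assignments, the remaining calls form a composition of at most $8mp\lesssim d^5$ algorithms that are $(\eps_0,\delta_0)$-DP. So Step 4 is $(\eps_1/2,\delta_1/2)$-DP for some $\eps_0,\delta_0$ with $1/\eps_0\lesssim d^{5/2}/\eps_1\lesssim d^4/\eps$ and $\log(1/\delta_0)=O(\Lambda)$. The bound on $t$ follows from \eqref{eq:t}.
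\end{proof}

With this value of $t$, the second term of \eqref{eq:main} lets us apply Lemma~\ref{lem:deep} with $\alpha'=\alpha/(4(J+1))$.

\subsection{The Accuracy of One Batch}\label{sec:batch}
We first record why the points of $V(G)$ are useful.

\begin{lemma}\label{lem:simplex}
Every $x\in\cX$ is a convex combination, with strictly positive weights, of a set $\sigma(x)\subseteq V(G)$ that has at most $D$ points and is not cut by $G$.
\end{lemma}
\begin{proof}
Consider the polyhedron defined by $f\ge0$ for all $f\in G$ with $f(x)\ge0$, and $f\le0$ for all $f\in G$ with $f(x)\le0$. It contains $x$ and lies in the initial cube, so it is a polytope. Its vertices belong to $V(G)$, and no member of $G$ cuts them. Apply Carath\'eodory's theorem and discard the vertices of weight zero.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{lem:batch}
Condition on the history before a batch, and suppose that $\mu(U_\kappa)\le a$ for all $\kappa\in\cK$. With probability at least $1-\beta/B$, the set $V'$ obtained after the batch satisfies
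\[
P\big\{\kappa:s_{V'}(\kappa)\le(1-\gamma/2)a\big\}\ge\tfrac12.
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: the levels.} Let $\pi(x)=P\{\kappa:x\in U_\kappa\}$. Fix a data point $x$ and a level $j$. By Chernoff bounds, if $\pi(x)>2\cdot2^{-j}$ then $\PP(\hat\pi(x)\le2^{-j})\le e^{-m/6}$. Likewise, if $\pi(x)<2^{-j}/2$ then $\PP(\hat\pi(x)>2^{-j})\le e^{-m/6}$. So, outside an event of probability $n(J+1)e^{-m/6}$, every data point satisfies
\[
\pi(x)\le2^{1-\ell(x)},\qquad\text{and also}\qquad\pi(x)\ge2^{-\ell(x)-2}\ \text{ if }\ell(x)<J.
\]
Condition on such an outcome of the first round of draws. We have $\sum_x\mu(x)\pi(x)=\EE_{\kappa\sim P}\,\mu(U_\kappa)\le a$ and $2^Ja\ge1$. Hence
\begin{equation}\label{eq:levels}
\mu(\ell=j)\le4\cdot2^ja\qquad\text{for all }0\le j\le J.
\end{equation}
The number of sets in the list that contain a given data point is binomial with mean at most $2m$. Outside an event of probability $ne^{-2m/3}$, no data point is deleted. In that case the batch returns the same frames as an \emph{ideal} batch that uses the same randomness and skips the deletion.

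\medskip
\textbf{Step 2: the sampled frames form a net.} In the ideal batch, the $2^jm$ frames of level $j$ are i.i.d. Their law $\mathcal G_j$ is obtained by drawing $\kappa\sim P$ and taking the frame of $\Deep(U_{\kappa,j})$. It has finite support.

For each $\sigma\subset\RR^d$ with at most $D$ points, consider the set of frames that cut $\sigma$. Any $s$ frames contain at most $7D^4s$ functions. Which of these frames cut $\sigma$ is determined by the sign patterns of the functions at the points of $\sigma$. This family of sets therefore has at most $(14D^4s+1)^{dD}\le(15D^4s)^{D^2}$ traces on any $s$ frames. Apply Proposition~\ref{prop:net} with
\[
\rho_j=\frac{\gamma2^{-j}}{64(J+1)}\qquad\text{and}\qquad\zeta=\frac{\beta}{2B(J+1)}.
\]
The required sample size is $O(2^jd^3\Lambda^2)\le2^jm$.

The failure probabilities so far add up to at most $\beta/B$. Fix an outcome of the batch in which no failure occurs. Let $\sigma(x)\subseteq V'$ be the sets given by Lemma~\ref{lem:simplex} for the updated $G$. No sampled frame cuts $\sigma(x)$, so
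\begin{equation}\label{eq:rare}
\mathcal G_j\{g:g\text{ cuts }\sigma(x)\}\le\rho_j\qquad\text{for all }x\in\cX\text{ and all }j.
\end{equation}

\textbf{Step 3: an unsampled region.} The following experiment is used only in the analysis. Draw a fresh $\kappa\sim P$. For each $j$, let $g_j$ be the frame of a fresh run of $\Deep(U_{\kappa,j})$. Then $g_j$ has law $\mathcal G_j$. Put
\[
Z=\sum_{j=0}^J\mu\{x:\ell(x)=j\text{ and }g_j\text{ cuts }\sigma(x)\}.
\]
By \eqref{eq:levels} and \eqref{eq:rare}, $\EE Z\le\sum_j4\cdot2^ja\rho_j=\gamma a/16$. So $Z\le\gamma a/4$ with probability at least $3/4$.

Call a level $j$ \emph{heavy} if $\mu(U_{\kappa,j})\ge\alpha/(4(J+1))$. The other levels contain at most $a/4$ of the mass of $U_\kappa$. With probability at least $1-(J+1)/n\ge3/4$, the conclusion of Lemma~\ref{lem:deep} holds at every heavy level. With probability at least $1/2$, both of these events occur. Assume that they do.

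Let $H$ be any halfspace with trace $\kappa$. For each heavy $j$, Lemma~\ref{lem:frame} gives a subset of $U_{\kappa,j}$ of mass at least $\gamma\mu(U_{\kappa,j})$. Let $x$ be a point of this subset for which $g_j$ does not cut $\sigma(x)$. Then $\sigma(x)$ lies in $V'\cap H$ or in $V'\setminus H$, and hence $x\notin U_{V'}(H)$. Since $U_{V'}(H)\subseteq U_\kappa$, we conclude that
\[
\mu(U_{V'}(H))\le\mu(U_\kappa)-\gamma\Big(\mu(U_\kappa)-\frac a4\Big)+Z\le(1-\gamma)a+\frac{\gamma a}4+\frac{\gamma a}4=\Big(1-\frac\gamma2\Big)a.
\]
Thus $s_{V'}(\kappa)\le(1-\gamma/2)a$ with probability at least $1/2$ over the experiment. This event depends only on $\kappa$, whose law is $P$, and the lemma follows.
\end{proof}

\subsection{Putting it Together}\label{sec:together}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Privacy is Lemma~\ref{lem:priv}, and the bound on $|V|$ is in \eqref{eq:sizes}. With probability at least $1-\beta$, the conclusion of Lemma~\ref{lem:batch} holds in every batch in which its hypothesis holds. On this event we show by induction that $V$ is an $a$-scaffold at the start of the stage with parameter $a$. This is trivial for $a=1$.

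Consider a stage that starts with an $a$-scaffold, so that $\mu(U_\kappa)\le a$ for all $\kappa$. Let $b=(1-\gamma/2)a$ and
\[
\Phi(V)=\sum_{\kappa\in\cK}2^{\lambda s_V(\kappa)}.
\]
Scores never increase. By Lemma~\ref{lem:batch}, the classes whose score exceeds $b$ after a batch contributed at most half of $\Phi$ before it. Therefore
\[
\Phi(V')\le\tfrac12\Phi(V)+|\cK|2^{\lambda b}.
\]
Initially $\Phi\le|\cK|2^{\lambda a}$, and $\lambda(a-b)=2\Gamma$. After the $2\Gamma$ batches, using \eqref{eq:sizes}, we get
\[
\Phi\le2^{-2\Gamma}|\cK|2^{\lambda a}+2|\cK|2^{\lambda b}=3|\cK|2^{\lambda b}\le2^{\lambda b+\Gamma}.
\]
Every score is then at most $b+\Gamma/\lambda=(1-\gamma/4)a$. Every halfspace has some trace in $\cK$, so $V$ is now a $(1-\gamma/4)a$-scaffold. This completes the induction. After the last stage, $V$ is an $\alpha$-scaffold.
\end{proof}

\section{From Scaffolds to Synthetic Data}\label{sec:release}

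In this section we prove Theorem~\ref{thm:release}.

\subsection{Proof Sketch}
A scaffold leaves us with $\exp(\tilde O(d^2))$ halfspaces, which distinguish $\exp(\tilde O(d^3))$ types of points. Proposition~\ref{prop:pmw} would now give the leading term $d^{7/2}/(\eps\alpha^2)$. To reach $d^{3/2}$, we compress both the queries and the domain to size $\exp(\tilde O(d))$. Such a compression exists for every known distribution. We then search privately for a public distribution whose compression also works for $\mu$.

\subsection{A Non-private Compression}
Let $\cC$ be a nonempty family of subsets of a finite set $\cY$. Let $A\ge2$ and $v,w\ge1$. We say that $\cC$ has \emph{type} $(A,v,w)$ if, for all $s\ge1$, it has at most $(As)^v$ traces on any $s$ points, and any $s$ of its members split $\cY$ into at most $(As)^w$ atoms. The next lemma is a variant of the regularity lemmas for bounded VC dimension \cite{LS10,FPS19}.

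\begin{lemma}\label{lem:compress}
Let $\cC$ have type $(A,v,w)$, let $\nu$ be a distribution on $\cY$, and let $\xi\in(0,\frac12)$. There are a partition $\Pi$ of $\cY$ and, for each $C\in\cC$, a union $\tilde C$ of cells of $\Pi$, such that $\nu(C\triangle\tilde C)\le2\xi$ and
\[
\log|\Pi|=O\big(w\log(Avw/\xi)\big),\qquad\log|\{\tilde C:C\in\cC\}|=O\big(v\log(Av/\xi)\big).
\]
\end{lemma}
\begin{proof}
Symmetric differences of members of $\cC$ have at most $(As)^{2v}$ traces on $s$ points. By Proposition~\ref{prop:net}, some set of $O(v\xi^{-1}\log(Av/\xi))$ points meets every such difference of mass greater than $\xi$. Keep one member of $\cC$ for each trace on this set. This gives $\cC_0\subseteq\cC$ with $\log|\cC_0|=O(v\log(Av/\xi))$, and every member of $\cC$ is within $\xi$ of a member of $\cC_0$. It suffices to approximate the members of $\cC_0$ within $\xi$.

For a partition $\Pi$, draw $y\sim\nu$, and then draw $y'$ from $\nu$ conditioned on the cell of $y$. Let $\iota(C)$ be the probability that $C$ contains exactly one of $y$ and $y'$. Thus
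\[
\iota(C)=\sum_{S\in\Pi}\nu(S)\cdot2\nu(C\mid S)\big(1-\nu(C\mid S)\big).
\]
By concavity, $\iota(C)$ does not increase when $\Pi$ is refined. Let $\tilde C$ be the union of the cells in which $C$ has conditional mass at least $1/2$. Then $\nu(C\triangle\tilde C)\le\iota(C)$.

Start with the trivial partition, and let $\mathcal B=\{C\in\cC_0:\iota(C)>\xi\}$. Suppose that $\mathcal B$ is nonempty. The sets $\{C\in\mathcal B:C\text{ separates }y\text{ and }y'\}$, indexed by pairs $y,y'$, have at most $(As)^{2w}$ traces on $s$ members of $\mathcal B$. Apply Proposition~\ref{prop:net} to the uniform measure on $\mathcal B$. We find $O(w\xi^{-1}\log(Aw/\xi))$ members such that any two points in one of their atoms are separated by at most a $\xi/2$ fraction of $\mathcal B$.

Refine $\Pi$ by these members. The average of $\iota$ over $\mathcal B$ is now at most $\xi/2$, so at most half of $\mathcal B$ still has $\iota>\xi$. After at most $1+\log_2|\cC_0|$ rounds, $\mathcal B$ is empty. The final partition consists of the atoms of $s\le(Avw/\xi)^{O(1)}$ members of $\cC$, so $|\Pi|\le(As)^w$.
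\end{proof}

\subsection{A Private Compression}
We use the weight-doubling method familiar from \cite{BG95}.

\begin{proposition}\label{prop:finite}
Let $\cC$ have type $(A,v,w)$ with $A\le n$, and suppose that
\[
n\gtrsim\frac{v\sqrt w}{\eps\alpha^2}+\frac{\sqrt{\log(2|\cY|)}\,\log(2|\cC|)}{\eps\alpha^{3/2}}.
\]
There is an $(\eps,\delta)$-DP algorithm on $\cY^n$ which, with probability at least $1-\beta$, estimates $\mu(C)$ within $\alpha$ for every $C\in\cC$.
\end{proposition}
\begin{proof}
Give each point of $\cY$ weight one, and set $\xi=\alpha/24$. Run at most $T=\lfloor8\alpha^{-1}\log_2|\cY|\rfloor+1$ rounds of the following procedure.

Apply Lemma~\ref{lem:compress} to the normalized weights, which are public. Select $C\in\cC$ by the exponential mechanism with score $\mu(C\triangle\tilde C)$, and estimate its score by adding Laplace noise. If the estimate is at most $3\alpha/8$, stop. Otherwise, double the weight of every point of $C\triangle\tilde C$.

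We make these $2T$ private steps $(\eps/2,\delta/2)$-DP in total. With probability at least $1-\beta/2$, all selections and estimates are accurate within $\alpha/16$, provided that $n\gtrsim\sqrt T\log(2|\cC|)/(\eps\alpha)$. This condition follows from the hypothesis. Assume that they are accurate.

In a doubling round, the doubled set has $\mu$-mass at least $\alpha/4$. The $\mu$-average of $\log_2(\text{weight})$ therefore grows by at least $\alpha/4$. The total weight grows by a factor of at most $1+2\xi$. No weight exceeds the total, so after $s$ doubling rounds
\[
\frac{s\alpha}4\le\log_2|\cY|+s\log_2(1+2\xi)\le\log_2|\cY|+\frac{s\alpha}8.
\]
Hence $s<T$, and the procedure stops. At that moment $\mu(C\triangle\tilde C)\le\alpha/2$ for all $C\in\cC$.

Take the compression from the last round, and replace each record by its cell in $\Pi$. Apply Proposition~\ref{prop:pmw} to the sets $\tilde C$, with all four parameters $\alpha,\beta,\eps,\delta$ halved. By Lemma~\ref{lem:compress}, it suffices that $n\gtrsim v\sqrt w/(\eps\alpha^2)$. Report the estimate of $\mu(\tilde C)$ as the estimate of $\mu(C)$.
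\end{proof}

\subsection{The Release Algorithm}
\begin{proof}[Proof of Theorem \ref{thm:release}]
We give half of each of $\eps,\delta,\beta$ to each of two steps.

First, compute an $\alpha/(4k)$-scaffold $V$ by Theorem~\ref{thm:main}. Choose one halfspace for each trace on $V$, obtaining a family $\mathcal H$ with $\log|\mathcal H|\lesssim d^2$. Let $\cC$ consist of the sets $\varphi(H_1',\dots,H_k')$ with all $H_i'\in\mathcal H$. For each $R\in\mathcal R_\varphi$, fix a representation $R=\varphi(H_1,\dots,H_k)$, and replace every $H_i$ by the member of $\mathcal H$ with the same trace. This gives a set $C_R\in\cC$, determined by $R$ and $V$. If $V$ is indeed a scaffold, then $\mu(R\triangle C_R)\le\alpha/4$ for all $R$.

Second, let $\cY$ be the set of atoms into which $\mathcal H$ splits $\cX$. Then $|\cY|\le(2|\mathcal H|+1)^d$, and so $\log|\cY|\lesssim d^3$. Also $\log|\cC|\lesssim kd^2$. As a family on $\cY$, the class $\cC$ has at most $(s+1)^{kD}$ traces on $s$ points, and any $s$ of its members have at most $(2ks+1)^d$ atoms. It therefore has type $(3k,kD,d)$. Replace each record by its atom, and apply Proposition~\ref{prop:finite} with accuracy $\alpha/4$. Let $a_R$ be the resulting estimate for $C_R$.

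With probability at least $1-\beta$ we have $|a_R-\mu(R)|\le\alpha/2$ for all $R\in\mathcal R_\varphi$. Output any distribution $\hat\mu$ on $\cX$ with $|a_R-\hat\mu(R)|\le\alpha/2$ for all $R$, or an arbitrary distribution if none exists. This is post-processing. On the success event $\mu$ itself qualifies, so the output is within $\alpha$ of $\mu$ on $\mathcal R_\varphi$.

The two steps together require
\[
n\gtrsim\frac{k^{3/2}d^6}{\eps\alpha^{3/2}}+\frac{kd^{11}\log^*|\cX|}{\eps\alpha}+\frac{kd^{3/2}}{\eps\alpha^2}+\frac{kd^{7/2}}{\eps\alpha^{3/2}}.
\]
The last term is at most the first. The first is the geometric mean of $kd^{3/2}/(\eps\alpha^2)$ and $k^2d^{21/2}/(\eps\alpha)$. The hypothesis of the theorem therefore suffices.
\end{proof}

\end{document}
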